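\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title[Steady 2-D flows with arbitrary force]{Existence of steady 2-D Navier--Stokes flows with arbitrary force via Couette flow in whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stationary Navier--Stokes equations in $\R^2$ with a smooth compactly supported force and a Couette flow prescribed at infinity. We prove that a solution attaining this flow exists for every force and every non-zero shear rate, without smallness or symmetry. The same holds for every non-constant affine flow at infinity. The mechanism is the extra decay which the background flow gives to the vorticity in the whole space. The key estimate shows that this decay survives when the drift is perturbed by a bounded field of arbitrary size, and it yields a sublinear a priori bound for the velocity. For strong shear we also obtain local uniqueness and the leading term of the far field.
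\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the stationary Navier--Stokes system in the plane,
\begin{equation}\label{NS}
\begin{cases}
-\Delta v+v\cdot\nabla v+\nabla p=f,\quad \dv v=0, & X=(x,y)\in\R^2,\\
v(X)-V(X)\to0, & |X|\to\infty .
\end{cases}
\end{equation}
The force $f$ is smooth and compactly supported, and the flow at infinity is
\[
V(X)=\sA X+U,\qquad \sA\in\R^{2\times2},\quad \operatorname{tr}\sA=0,\quad U\in\R^2 .
\]
Every such $V$ solves the unforced equations. The model case is the Couette flow
\begin{equation}\label{Couette}
V=(Ay,0)+U,\qquad A>0 .
\end{equation}
The viscosity has been scaled to one, so large data mean large Reynolds number. We ask whether \eqref{NS} is solvable for all data.

For $\sA=0$ this is the whole-plane form of a question raised by Leray \cite{Leray}. It belongs to the second problem in Yudovich's list \cite{Yud}; see also \cite{Galdi}. Solutions with finite Dirichlet integral can be constructed, but in two dimensions that integral does not control the limit at infinity. Gilbarg--Weinberger \cite{GW} and Amick \cite{Amick} analyzed the far field of such solutions. The prescribed limit was obtained by Finn--Smith \cite{FS} for slow flow past an obstacle, and by Yamazaki \cite{Yam} for small forces with symmetry. For general forces, the best result known to us is that of Guillod--Korobkov--Ren \cite{GKR}. They verify the limit when $|U|$ is large compared with $f$, and when $U=0$ and $\int f=0$.

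For $\sA\ne0$ even the bound on the Dirichlet integral is in general unavailable, because the energy identity for $u=v-V$ contains the indefinite term $\int u\cdot\sA u$. Bretherton \cite{Breth} treated slow shear flow past a cylinder by formal matched expansions. He observed that a steady line source in a shear produces an algebraically decaying field with two wakes. When $V$ is a rigid rotation, \eqref{NS} is the equation of steady flow in a rotating frame, for which Hishida \cite{His} developed the linear theory and Higaki--Maekawa--Nakahara \cite{HMN} a nonlinear theory for small data. Recently Masmoudi--Raees--Zhao \cite{MRZ} studied Couette flow on $\mathbb T\times\R$ under forces that are small in terms of the viscosity. We know of no earlier existence theorem for \eqref{NS} with a general large force and a shear at infinity.

For strong shear we draw on the work of Deng--Shi--Wang--Wang \cite{DSWW} on the Keller--Segel equation; see also \cite{DSW,WW}. They exploit the fact that in the whole space a Couette flow improves the decay of the entire Green's function by a factor $(1+At)^{-1}$, and they estimate that function on regions adapted to its anisotropic scales. For a stationary problem in the plane this factor is decisive. The heat kernel decays like $t^{-1}$ and is not integrable in time, which is the Stokes paradox. The sheared kernel decays like $t^{-2}$. Its time integral is of size
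\begin{equation}\label{rates}
|x|^{-2/3}\ \text{ along the stream},\qquad |y|^{-2}\ \text{ across the stream}.
\end{equation}
In \cite{DSWW} the gain is combined with a large amplitude $A$, as it is in Theorem \ref{thm2}. Theorem \ref{thm1} rests on vorticity bounds which resemble \eqref{rates} and hold at any amplitude.

Write $u=v-V$ and $\omega=\curl u=\partial_xu_2-\partial_yu_1$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $\sA\neq0$ be trace-free, $U\in\R^2$ and $f\in C_c^\infty(\R^2)^2$. Then \eqref{NS} has a smooth solution satisfying
\begin{equation}\label{decay}
|u(X)|\le C\frac{\log(2+|X|)}{(1+|X|)^{1/6}},\qquad |\omega(X)|\le \frac{C}{(1+|X|)^{2/3}},\qquad \|\nabla\omega\|_{L^2}\le\|f\|_{L^2},
\end{equation}
where $C=C(\sA,U,f)$. Moreover, every smooth solution of \eqref{NS} for which $\omega\to0$ at infinity satisfies \eqref{decay}.
\end{theorem}

Thus, among affine flows at infinity, only the constant stream is left undecided. For strong shear the explicit Green's function gives more. Let $\cX$ be the space with norm
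\[
\|\phi\|_{\cX}=\int_\R\|\phi(\cdot,y)\|_{L^2(\R)}\,dy ,
\]
let $K_t$ be Kolmogorov's kernel \cite{Kol}, and define $\Theta$ by
\[
K_t(x,y)=\frac{\sqrt3}{2\pi At^2}\exp\Big(-\frac{y^2}{4t}-\frac{3(x-Aty/2)^2}{A^2t^3}\Big),\qquad
\Theta=\int_0^\infty(At\,\partial_x+\partial_y)K_t\,dt .
\]

\begin{theorem}\label{thm2}
There is an absolute constant $c_0>0$ with the following property. Let $V$ be given by \eqref{Couette}, let $f\in C_c^\infty(\R^2)^2$, and suppose $A\ge c_0^{-4}\|f\|_{L^1}^2$. Then \eqref{NS} has exactly one smooth solution $v$ with $\omega\to0$ at infinity and $\|\omega\|_{\cX}\le c_0A^{1/4}$. If $U_2=0$, then
\[
R^3\omega(R^3x,Ry)\longrightarrow-\Big(\int_{\R^2}f_1\Big)\Theta(x,y)\quad\text{in }\mathcal S'(\R^2)\text{ as }R\to\infty .
\]
\end{theorem}

The profile is not trivial, since $\Theta(x,0)=-1/(2\sqrt3\,\pi x)$. It describes two wakes of width $|x|^{1/3}$, one on each side of the force.

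\begin{remark}
Theorem \ref{thm1} does not cover $\sA=0$ or flow past an obstacle. For general data we do not claim uniqueness, nor that the exponents in \eqref{decay} are optimal.
\end{remark}

The difficulty in Theorem \ref{thm1} is that the vorticity is transported by $V+u$, and $u$ is not small. Near a line where the shear vanishes, $u$ may create long closed eddies, so the Green's function of the true drift is not a perturbation of the explicit one. We therefore prove analogues of \eqref{rates} directly for the true drift, keeping track of $N\approx\|u\|_{L^\infty}$. At distance $R\gg N$ we divide the plane into a wake region of width $(NR)^{1/2}$, which allows for such eddies, and its complement. We show that $|\omega|\lesssim N^{1/3}R^{-2/3}$ everywhere at this distance, and that $\omega$ is much smaller outside the wake. Since $\frac23>\frac12$, the Biot--Savart integral converges, and we arrive at $N\le CN/\log N$.

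Two ideas in this proof are borrowed. The first is the auxiliary function $\gamma$ which Amick \cite{Amick} introduced for flows with constant limit, together with its monotonicity structure. The second is the combination of the maximum principle with energy bounds on circles, used in \cite{GW} and, for general divergence-free drifts, in \cite{SSSZ}. What is new is that $\gamma$ forces the variation of $\omega$ into a sublevel set of the stream function, and that a non-zero velocity gradient makes this set thin.

Section \ref{s2} collects elementary lemmas. Section \ref{s3} contains the estimates of the Green's function, first for the Couette flow and then for a perturbed drift. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s4}.

\section{Preliminaries}\label{s2}

We use polar coordinates $(r,\theta)$, and write $B_r$ and $S_r$ for the disc and the circle of radius $r$ about the origin. Set $X^\perp=(-y,x)$, $\nabla^\perp=(-\partial_y,\partial_x)$, and let $\cK(X)=X^\perp/(2\pi|X|^2)$ be the Biot--Savart kernel. The space of continuous functions vanishing at infinity is $C_0$.

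Since $\curl V$ is constant, a smooth field $v=V+u$ with $\dv u=0$ solves the momentum equation for some $p$ if and only if
\begin{equation}\label{vort}
-\Delta\omega+v\cdot\nabla\omega=g,\qquad g=\curl f=-\dv f^\perp .
\end{equation}
Note that $\int g=0$. For $\sA\ne0$ we have $\sA X=\nabla^\perp Q$ with a non-zero quadratic form
\[
Q=r^2q(\theta),\qquad q(\theta)=q_0+q_1\cos2(\theta-\theta_0).
\]

\begin{lemma}\label{sub}
For all $\lambda>0$ we have $|\{\theta:|q|\le\lambda\}|\le C\sqrt\lambda$. If $q_1\ne0$ and $e$ is a $2\pi$-periodic $C^2$ function with $|e'|+|e''|\le|q_1|/4$, then the circle is a union of at most $12$ arcs on each of which $q+e$ is monotone, and
\[
|\{\theta:|q+e|\le\lambda\}|\le C\sqrt\lambda .
\]
The constants depend only on $q$.
\end{lemma}

\begin{proof}
The case $q_1=0$ is trivial. Otherwise, split the circle into four arcs where $|\sin2(\theta-\theta_0)|\ge2^{-1/2}$ and four where $|\cos2(\theta-\theta_0)|\ge2^{-1/2}$. On an arc of the first kind $|(q+e)'|\ge|q_1|$, so the sublevel set has measure at most $C\lambda$. On an arc of the second kind $|(q+e)''|\ge|q_1|$. There are then at most two intervals of monotonicity, and $|(q+e)'|\ge|q_1|\sqrt\lambda$ outside an interval of length $2\sqrt\lambda$. So the sublevel set has measure at most $C\sqrt\lambda$. For $\lambda\ge1$ the claim is obvious.
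\end{proof}

To estimate the velocity we use the majorant
\[
I\phi(X)=\int_{\R^2}\frac{|\phi(X')|}{|X-X'|}\,dX' .
\]

\begin{lemma}\label{pot}
Let $R\ge2$ and let $\phi$ vanish outside $B_{2R}$. Then
\[
I\phi\le CR\|\phi\|_{L^\infty},\qquad I\phi\le CR^{-1}\|\phi\|_{L^\infty}+C\|\phi\|_{L^2}\sqrt{\log R}.
\]
If $\phi$ also vanishes outside a strip of width $d\ge1$, then $I\phi\le Cd\,\|\phi\|_{L^\infty}\log R$.
\end{lemma}

\begin{proof}
The first bound is immediate. For the second, split the integral at $|X-X'|=1/R$ and use the Cauchy--Schwarz inequality on the outer part. For the third, the integral of $|X-X'|^{-1}$ over a segment of length $4R$, on a line at distance $\delta$ from $X$, is at most $C\log(2+R/\delta)$. Now integrate across the strip.
\end{proof}

\begin{lemma}\label{BS}
For $\phi,\tilde\phi\in\cX$ we have $\|(\cK*\phi)\tilde\phi\|_{L^1}\le\|\phi\|_{\cX}\|\tilde\phi\|_{\cX}$ and $\int(\cK*\phi)\phi=0$.
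\end{lemma}

\begin{proof}
Since $\|\cK(\cdot,y)\|_{L^2}=C|y|^{-1/2}$, the convolution converges absolutely for almost every $y$. The Fourier transform of $\cK(\cdot,y)$ in $x$ is $-\frac12e^{-|ky|}(\sgn y,\ i\sgn k)$, which has modulus at most one. By Plancherel's and Minkowski's inequalities,
\[
\|(\cK*\phi)(\cdot,y)\|_{L^2}\le\|\phi\|_{\cX}\quad\text{for almost every }y .
\]
This gives the first claim. The second holds on $C_c^\infty$ because $\cK$ is odd, and extends by density.
\end{proof}

\section{The estimates of Green's function}\label{s3}

\subsection{The Green's function of the Couette flow}
Let $V$ be as in \eqref{Couette}, and let $\Phi_t$ be its area-preserving flow map,
\[
\Phi_t(x,y)=\big(x+Aty+U_1t+\tfrac12AU_2t^2,\ y+U_2t\big).
\]
As in \cite{DSWW}, the Green's function of $\partial_t+V\cdot\nabla-\Delta$ is $G_t(X-\Phi_tX')$, where
\begin{equation}\label{Ghat}
\widehat G_t(k,\eta)=\exp\Big(-\int_0^t\big(k^2+(\eta+Aks)^2\big)ds\Big)=e^{-t(\eta+Akt/2)^2-\sigma k^2},\qquad\sigma=t+\frac{A^2t^3}{12}.
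\end{equation}
Hence $G_t=a_t(y)\,a_\sigma(x-Aty/2)$ with $a_t(z)=(4\pi t)^{-1/2}e^{-z^2/4t}$. Replacing $\sigma$ by $A^2t^3/12$ gives $K_t$, whose time integral equals $cA^{-1/3}|x|^{-2/3}$ on the $x$-axis and $c'A^{-1}y^{-2}$ on the $y$-axis. These are the rates \eqref{rates}.

The solution at time $t$ with initial value $\dv h$ is $\int D_t(X-\Phi_tX')\cdot h(X')\,dX'$, where
\[
D_t=\big(\partial_xG_t,\ (At\,\partial_x+\partial_y)G_t\big).
\]
We define the stationary solution operator by
\[
\cT h(X)=\int_0^\infty\!\!\int_{\R^2}D_t(X-\Phi_tX')\cdot h(X')\,dX'\,dt .
\]

\begin{lemma}\label{T}
Let $h\in L^1(\R^2)^2$. Then $(-\Delta+V\cdot\nabla)\cT h=\dv h$ in the sense of distributions, and
\begin{equation}\label{TX}
\|\cT h\|_{\cX}\le C_1A^{-1/4}\|h\|_{L^1}
\end{equation}
with an absolute constant $C_1$. Suppose also that $h\in L^\ell$ with $1\le\ell<\infty$. If $\frac43<p\le\infty$ and $0\le\frac1\ell-\frac1p<\frac12$, then $\cT h\in L^p$, and $\cT h\in C_0$ when $p=\infty$.
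\end{lemma}

\begin{proof}
We have $D_t=(a_ta_\sigma',\ a_t'a_\sigma+\frac{At}2a_ta_\sigma')$, with the arguments as above, and $\sigma\approx t(1+At)^2$. Therefore
\[
\|D_t\|_{L^p}\le Ct^{-\frac12-(1-\frac1p)}(1+At)^{-(1-\frac1p)},\qquad \|D_t\|_{\cX}\le Ct^{-\frac34}(1+At)^{-\frac12}.
\]
The norm of $\cX$ is translation invariant, so \eqref{TX} follows by integrating the second bound in $t$.

For the $L^p$ statement, use Young's inequality from $L^\ell$ to $L^p$ when $t\le1$, and from $L^1$ to $L^p$ when $t\ge1$. The resulting powers $t^{-\frac12-(\frac1\ell-\frac1p)}$ and $t^{-\frac12-2(1-\frac1p)}$ are integrable on the respective intervals. When $p=\infty$ the integrand belongs to $C_0$ for each $t$, and so does the integral.

Finally, $-\Delta+V\cdot\nabla$ applied to the integral over $(0,T)$ gives $\dv h$ minus the solution at time $T$. The latter tends to zero in $\cX$.
\end{proof}

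\subsection{The Green's function of a perturbed drift}\label{s32}
Now let $\sA\ne0$ be arbitrary. After the rescaling $v(X)\mapsto av(aX)$ we may assume that $\operatorname{supp}f\subset B_1$. Put $m=\|g\|_{L^1}$.

Fix $L\ge3$ and a bounded divergence-free field $u\in C^1(\R^2)\cap C^\infty(B_L)$ with
\begin{equation}\label{hyp}
\|\nabla^2u\|_{L^2(\R^2)}\le\|f\|_{L^2}.
\end{equation}
Set $v=V+u$ and $N=2+|U|+\|u\|_{L^\infty}$. In the rest of this section, constants depend only on $\sA$ and $f$. They do not depend on $L$, $u$ or $N$. We write $v=\nabla^\perp\Psi$, where
\begin{equation}\label{Psi}
\Psi=Q+\psi,\qquad \psi(0)=0,\qquad|\nabla\psi|\le N,\qquad|\psi|\le Nr .
\end{equation}
We estimate the Green's operator of this drift acting on $g$. That is, let $w\in C^2(\overline{B_L})\cap C^\infty(B_L)$ solve
\begin{equation}\label{lin}
-\Delta w+v\cdot\nabla w=g\ \text{ in }B_L,\qquad w=0\ \text{ on }S_L .
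\end{equation}
Extend $w$ by zero, and let $M(r)=\max_{S_r}|w|$. The first lemma uses only $\dv v=0$.

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item $\|\nabla w\|_{L^2}\le\|f\|_{L^2}$, and $\int_{\{|w|\le s\}}|\nabla w|^2\le ms$ for all $s>0$.
\item $\int_{S_L}\partial_rw=0$ and $\int_{S_L}|\partial_rw|\le m$, the derivative being taken from inside.
\item $M$ is non-increasing on $[1,\infty)$, and $w$ has a zero on every circle $S_r$ with $r\ge1$.
\item $M(R)\le2\pi m/\log R$ for $R>1$, and $\|w\|_{L^\infty}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Test \eqref{lin} with $w$, and with the truncation of $w$ to $[-s,s]$. The drift term vanishes in both cases. Also, $\nabla w=0$ almost everywhere on $\{|w|=s\}$.

(2) Integrating \eqref{lin} gives $\int_{S_L}\partial_rw=-\int g=0$. Let $w^\pm\ge0$ solve \eqref{lin} with right-hand sides $g_\pm=\max(\pm g,0)$. Then $\partial_rw^\pm\le0$ on $S_L$, so $\int_{S_L}|\partial_rw^\pm|=\int g_\pm$. Since $w=w^+-w^-$, the bound follows.

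(3) Monotonicity is the maximum principle in $B_L\setminus B_r$. Suppose $w>0$ on $S_r$ with $1\le r<L$. Then $w>0$ in $B_L\setminus B_r$, and Hopf's lemma gives $\partial_rw<0$ on $S_L$. This contradicts (2). The case $w<0$ is the same.

(4) Let $s=M(R)>0$. By (3), each $S_r$ with $1\le r\le R$ contains an arc on which $|w|\le s$ and along which $|w|$ goes from $0$ to $s$. Hence
\[
s^2\le2\pi r\int_{S_r\cap\{|w|\le s\}}|\nabla w|^2 .
\]
Divide by $r$, integrate over $(1,R)$ and use (1). This gives $s^2\log R\le2\pi ms$. Finally, for $k\ge M(2)$ the functions $(\pm w-k)_+$ are supported in $\overline{B_2}$. The drift drops out when they are used as test functions, so Stampacchia's truncation argument \cite{Sta} gives $\|w\|_{L^\infty}\le M(2)+C\|g\|_{L^\infty}$.
\end{proof}

The next lemma is the version of Amick's function that we need. It says that $w$ is almost constant along curves on which $|\Psi|$ is large and varies regularly.

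\begin{lemma}\label{amick}
Let $J$ be a smooth arc in $\{2\le r\le L\}$ with endpoints $P_1,P_2$, on which $\Psi\neq0$. Then
\begin{equation}\label{key}
|w(P_1)-w(P_2)|\le CN\Big(\sup_J\frac1{|\Psi|}+\operatorname{Var}_J\frac1\Psi\Big)+\int_J\frac{|\nabla w|}{|\Psi|}.
\end{equation}
If $\Psi$ is monotone along $J$, the total variation in \eqref{key} is at most the supremum.
\end{lemma}

\begin{proof}
In $\{1\le r\le L\}$ we have
\[
\dv(\nabla w+\Psi\nabla^\perp w)=\Delta w-v\cdot\nabla w=0 .
\]
The flux of this field through $S_L$ is zero, by Lemma \ref{basic}(2) and the boundary condition. So there is a single-valued function $\gamma$ with
\begin{equation}\label{gamma}
\nabla\gamma=\nabla^\perp w-\Psi\nabla w,\qquad\text{that is,}\qquad \nabla w=-\frac{\Psi\nabla\gamma+\nabla^\perp\gamma}{1+\Psi^2}.
\end{equation}

By Lemma \ref{basic}(1) we can choose $r_0\in(1,2)$ with $\int_{S_{r_0}}|\nabla w|\le C$. Since $|\Psi|\le CN$ in $B_2$, we get $\osc_{S_{r_0}}\gamma\le CN$. On $S_L$ the tangential derivative of $\gamma$ is $\partial_rw$, so $\osc_{S_L}\gamma\le m$.

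Let $t$ be a regular value of $\gamma$ which is attained in $\{r_0<r<L\}$ but on neither boundary circle. Then $\{\gamma=t\}$ contains a smooth closed curve. In the direction $\nabla^\perp\gamma/|\nabla\gamma|$ of this curve, the derivative of $w$ equals $-|\nabla\gamma|/(1+\Psi^2)<0$, by \eqref{gamma}. That is impossible on a closed curve. By Sard's theorem, the interval $\gamma(\{r_0\le r\le L\})$ is therefore covered by $\gamma(S_{r_0})\cup\gamma(S_L)$ up to a null set. Hence
\[
\osc_{\{r_0\le r\le L\}}\gamma\le CN .
\]

Along $J$, with unit tangent $\tau$, \eqref{gamma} reads
\[
\partial_\tau w=-\frac{\partial_\tau(\gamma-\gamma(P_1))}{\Psi}+\frac{\nabla^\perp w\cdot\tau}{\Psi}.
\]
Integrating the first term by parts gives \eqref{key}.
\end{proof}

We now prove the analogue of the streamwise rate in \eqref{rates}.

\begin{lemma}\label{radial}
There is a constant $\kappa\ge2$ such that $M(r)\le CN^{1/3}r^{-2/3}$ for all $r\ge R_0:=2\kappa N$.
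\end{lemma}

\begin{proof}
Let $R\ge\kappa N$ and $s=M(2R)$. We may assume $s>0$, so that $2R<L$.

\textbf{Step 1. Choice of a circle.}
The Gagliardo--Nirenberg inequality and \eqref{hyp} give
\[
\|\nabla u\|_{L^4}^2\le C\|u\|_{L^\infty}\|\nabla^2u\|_{L^2}\le CN .
\]
By this bound, \eqref{hyp}, Lemma \ref{basic}(1) and Chebyshev's inequality, there is $r\in(R,2R)$ such that
\begin{equation}\label{good}
\int_{S_r}|\nabla u|^4\le\frac{CN^2}R,\qquad\int_{S_r}|\nabla^2u|^2\le\frac CR,\qquad\int_{S_r\cap\{|w|\le s\}}|\nabla w|^2\le\frac{Cs}R .
\end{equation}
Consequently
\begin{equation}\label{Du}
\max_{S_r}|\nabla u|^3\le\frac1{2\pi r}\int_{S_r}|\nabla u|^3+3\int_{S_r}|\nabla u|^2|\nabla^2u|\le\frac{CN}R\le\frac C\kappa .
\end{equation}
By Lemma \ref{basic}(3) there is an arc $J_0\subset S_r$ on which $|w|\le s$ and along which $|w|$ goes from $0$ to $s$. By \eqref{good} and Lemma \ref{basic}(4),
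\begin{equation}\label{J0}
\int_{J_0}|\nabla w|\le C\sqrt s\le C .
\end{equation}

\textbf{Step 2. The case $q_1\ne0$.}
On $S_r$ write $\Psi=r^2(q+e)$ with $e(\theta)=r^{-2}\psi(r,\theta)$. By \eqref{Psi},
\[
|e'|\le N/r,\qquad|e''|\le|\nabla u|+N/r .
\]
In view of \eqref{Du}, Lemma \ref{sub} applies once $\kappa$ is large. So for every $H>0$ the set $Z=J_0\cap\{|\Psi|\le H\}$ has length
\[
|Z|\le Cr\sqrt{H/r^2}=C\sqrt H .
\]
Moreover, $J_0\setminus Z$ is a union of at most $48$ arcs, on each of which $\Psi$ is monotone and $|\Psi|>H$. By \eqref{key} and \eqref{J0}, the absolute increments of $w$ over these arcs add up to at most $C_2N/H$.

Choose $H=2C_2N/s$. Then $\int_Z|\nabla w|\ge s/2$, and \eqref{good} yields
\[
\frac{s^2}4\le|Z|\int_Z|\nabla w|^2\le C\Big(\frac Ns\Big)^{1/2}\frac sR .
\]
Thus $s\le CN^{1/3}R^{-2/3}$.

\textbf{Step 3. The case $q_1=0$.}
For large $\kappa$ we have $|\Psi|\ge|q_0|r^2/2$ on $S_r$, and the tangential derivative of $\Psi$ is at most $N\le r$ in modulus. So \eqref{key} and \eqref{J0}, applied to the whole of $J_0$, give $s\le CNR^{-2}\le CN^{1/3}R^{-2/3}$.
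\end{proof}

For the transverse rate we introduce the wake region and the annuli
\[
\cW=\{X:\ r|q(\theta)|\le2N\},\qquad E_R=\{R<r\le2R\}.
\]
For the Couette flow, $\cW$ is the region $Ay^2\le4N|X|$.

\begin{lemma}\label{outer}
For $R\ge R_0$ we have $\|w\|_{L^2(E_R\setminus\cW)}\le C(N/R)^{1/4}$.
\end{lemma}

\begin{proof}
We may assume $R<L$. Put
\[
b(\theta)=\Big(\int_R^L|\nabla w(t,\theta)|^2\,t\,dt\Big)^{1/2}.
\]
Since $|w|\le M(R)$ outside $B_R$, Lemma \ref{basic}(1) gives $\int b^2\,d\theta\le mM(R)$.

Let $(r,\theta)\in E_R\setminus\cW$ with $r<L$. For $t\ge r$, \eqref{Psi} gives
\[
|\Psi(t,\theta)|\ge\tfrac12t^2|q(\theta)|,\qquad|\partial_t\Psi(t,\theta)|\ge2t|q(\theta)|-N>0 .
\]
So $\Psi$ is monotone on the radial segment from this point to $S_L$, where $w=0$. By \eqref{key} and the Cauchy--Schwarz inequality,
\[
|w(r,\theta)|\le C\,\frac{N+b(\theta)}{r^2|q(\theta)|}.
\]
On $E_R\setminus\cW$ we have $|q|>\varepsilon:=N/R$. Lemma \ref{sub} implies $\int_{\{|q|>\varepsilon\}}q^{-2}\,d\theta\le C\varepsilon^{-3/2}$. Therefore
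\[
\int_{E_R\setminus\cW}w^2\le\frac C{R^2}\Big(N^2\varepsilon^{-3/2}+M(R)\varepsilon^{-2}\Big)=C\Big(\frac NR\Big)^{1/2}+C\frac{M(R)}{N^2}.
\]
By Lemma \ref{radial}, the last term is at most $CR^{-2/3}\le C(N/R)^{1/2}$.
\end{proof}

\subsection{Conclusion}
The preceding lemmas give a bound for the induced velocity which is sublinear in the size of the drift.

\begin{proposition}\label{main}
In the setting of Section \ref{s32},
\begin{equation}\label{sublinear}
\|Iw\|_{L^\infty}\le\frac{CN}{\log N},
\end{equation}
and
\begin{equation}\label{pointwise}
|w(X)|\le\frac{CN}{(1+|X|)^{2/3}},\qquad Iw(X)\le CN^2\,\frac{\log(2+|X|)}{(1+|X|)^{1/6}} .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{basic}(4), $|w|\le C$ everywhere and $|w|\le C/\log R_0$ outside $B_{\sqrt{R_0}}$. The first bound of Lemma \ref{pot} gives
\begin{equation}\label{inner}
I(w1_{B_{R_0}})\le C\sqrt{R_0}+\frac{CR_0}{\log R_0}\le\frac{CN}{\log N}.
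\end{equation}

Let $R=2^jR_0$ with $j\ge0$. On $\cW\cap E_R$ we have $|Q|\le4NR$. The form $Q$ is either definite or a product of two non-zero real linear forms. In both cases $\cW\cap E_R$ is covered by two strips of width $C\sqrt{NR}$. We apply the third bound of Lemma \ref{pot} on $\cW\cap E_R$, and the second on $E_R\setminus\cW$. With Lemmas \ref{radial} and \ref{outer}, this gives
\begin{equation}\label{annulus}
\begin{aligned}
I(w1_{E_R})&\le CN^{1/3}R^{-2/3}\sqrt{NR}\,\log R+\frac CR+C\Big(\frac NR\Big)^{1/4}\sqrt{\log R}\\
&\le CN^{5/6}R^{-1/6}\log R .
\end{aligned}
\end{equation}
The sum over $j$ is at most $CN^{2/3}\log N$. Together with \eqref{inner}, this proves \eqref{sublinear}.

The first bound in \eqref{pointwise} follows from Lemmas \ref{basic}(4) and \ref{radial}. For $|X|\le8R_0$ the second follows from \eqref{sublinear}. Let $|X|>8R_0$. By \eqref{annulus}, the annuli with $R>|X|/4$ contribute at most $CN^{5/6}|X|^{-1/6}\log|X|$. On the rest of the plane $|X-X'|\ge|X|/2$. The same splitting as above shows that
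\[
\|w\|_{L^1(E_R)}\le C(NR)^{5/6},\qquad\|w\|_{L^1(B_{R_0})}\le CN^2 .
\]
So this part contributes at most $CN^2|X|^{-1/6}$.
\end{proof}

\section{The existence and far-field behavior of the solution}\label{s4}

We first solve a truncated nonlinear problem. The truncation is imposed on the vorticity, while the velocity is defined on the whole plane.

\begin{lemma}\label{trunc}
Let $\operatorname{supp}f\subset B_1$ and $L\ge3$. There is $\omega_L\in H_0^1(B_L)$, extended by zero, which solves \eqref{lin} with $v=V+u_L$ and $u_L=\cK*\omega_L$. The field $u_L$ satisfies the assumptions of Section \ref{s32}.
\end{lemma}

\begin{proof}
For $\phi\in L^4(B_L)$ the field $\cK*\phi$ is bounded and divergence-free, and it depends continuously on $\phi$ in $L^\infty$. By the Lax--Milgram theorem, \eqref{lin} with $v=V+\cK*\phi$ has a unique solution $w\in H_0^1(B_L)$. This solution depends continuously on $\phi$ and satisfies $\|\nabla w\|_{L^2}\le\|f\|_{L^2}$. Hence $\phi\mapsto w$ has relatively compact range in $L^4(B_L)$, and Schauder's theorem gives a fixed point $\omega_L$.

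By elliptic regularity $\omega_L\in W^{2,p}(B_L)$ for all $p<\infty$. Its extension by zero is therefore Lipschitz, and $u_L\in C^1(\R^2)$. Interior smoothness follows by iteration. Finally, $\|\nabla^2u_L\|_{L^2}=\|\nabla\omega_L\|_{L^2}\le\|f\|_{L^2}$ by Plancherel's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By scaling, assume $\operatorname{supp}f\subset B_1$.

\textbf{Existence.}
Apply Proposition \ref{main} with $u=u_L$ and $w=\omega_L$. Since $|u_L|\le I\omega_L$, the finite number $N=2+|U|+\|u_L\|_{L^\infty}$ satisfies
\begin{equation}\label{close}
N\le2+|U|+\frac{CN}{\log N}.
\end{equation}
Thus $N\le\max\{e^{2C},\,4+2|U|\}$, independently of $L$. By \eqref{pointwise} and Lemma \ref{basic}(1), the pair $(u_L,\omega_L)$ satisfies \eqref{decay} uniformly in $L$.

In $B_L$ this pair solves \eqref{vort} and $\Delta u_L=\nabla^\perp\omega_L$. Interior elliptic estimates bound all its derivatives on compact sets. So a subsequence converges in $C^\infty_{\rm loc}$ as $L\to\infty$. The limit satisfies $\dv u=0$, $\curl u=\omega$, \eqref{vort} and \eqref{decay}. Hence $v=V+u$ solves \eqref{NS}.

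\textbf{Bounds for every solution.}
Let $v$ be a smooth solution of \eqref{NS} with $\omega\to0$, and let $w_L$ solve the linear problem \eqref{lin} with this $v$. By the maximum principle, $|\omega-w_L|\le\max_{S_L}|\omega|$ in $B_L$, so $w_L\to\omega$ uniformly. The energy bound for $w_L$ then gives $\|\Delta u\|_{L^2}=\|\nabla\omega\|_{L^2}\le\|f\|_{L^2}$.

Since $u$ is bounded, Caccioppoli's inequality gives $\int_{B_{2R}}|\nabla u|^2=O(R)$. Let $\chi_R$ be a standard cutoff, equal to one on $B_R$ and supported in $B_{2R}$. Then
\[
\|\nabla^2u\|_{L^2(B_R)}\le\|\Delta(\chi_Ru)\|_{L^2}\le\|f\|_{L^2}+O(R^{-1/2}),
\]
so \eqref{hyp} holds. Proposition \ref{main} therefore applies to $w_L$, and by Fatou's lemma its bounds hold for $\omega$. In particular, $\cK*\omega$ converges absolutely and tends to zero at infinity. The field $u-\cK*\omega$ is harmonic and vanishes at infinity, so $u=\cK*\omega$. We obtain \eqref{close} again, and \eqref{decay} follows.
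\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $c_0=1/(4C_1)$, with $C_1$ from \eqref{TX}, and consider the equation
\begin{equation}\label{fixed}
\omega=-\cT h,\qquad h=f^\perp+(\cK*\omega)\,\omega .
\end{equation}
Since $\|f\|_{L^1}\le c_0^2A^{1/2}$, Lemmas \ref{BS} and \ref{T} show that $\omega\mapsto-\cT h$ maps the ball $\|\omega\|_{\cX}\le c_0A^{1/4}$ into itself, with Lipschitz constant at most $2C_1c_0=\frac12$. Let $\omega$ be its unique fixed point there, and let $u=\cK*\omega$.

\textbf{Regularity and decay.}
We apply Lemma \ref{T} three times. First, $h\in L^1$ gives $\omega\in L^p$ for $\frac43<p<2$. By the Hardy--Littlewood--Sobolev inequality, $u\in L^p$ for $4<p<\infty$, so $h\in L^\ell$ for $1\le\ell<2$. Second, this gives $\omega\in L^p$ for $\frac43<p<\infty$, whence $u\in C_0$ and $h\in L^3$. Third, we conclude that $\omega\in C_0$.

Equation \eqref{vort} holds in the sense of distributions, and local elliptic regularity makes $u$ and $\omega$ smooth. So $V+u$ solves \eqref{NS}.

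\textbf{Uniqueness.}
Take any solution in the stated class. The proof of Theorem \ref{thm1} shows that $u=\cK*\omega$. Hence $h\in L^1\cap L^\infty$ and $\cT h\in C_0$. The function $\omega+\cT h$ vanishes at infinity and is annihilated by $-\Delta+V\cdot\nabla$, so it is zero by the maximum principle. Thus $\omega$ is the fixed point of \eqref{fixed}.

\textbf{Far field.}
Let $U_2=0$ and $\omega^R(x,y)=R^3\omega(R^3x,Ry)$. Take the Fourier transform of \eqref{fixed}, use \eqref{Ghat}, and substitute $t=R^2\tau$. With $\eta_\tau=\eta+Ak\tau$, we find
\[
\widehat{\omega^R}(k,\eta)=-i\int_0^\infty e^{-iU_1k\tau/R-k^2\tau/R^4}\,\widehat K_\tau(k,\eta)\,\Big(\frac k{R^2},\eta_\tau\Big)\cdot\widehat h\Big(\frac k{R^3},\frac{\eta_\tau}R\Big)\,d\tau .
\]
For $R\ge1$ the integrand is bounded by
\[
C\|h\|_{L^1}\big(|k|+\tau^{-1/2}\big)e^{-A^2k^2\tau^3/24}.
\]
The integral of this bound in $\tau$ is $O(|k|^{1/3}+|k|^{-1/3})$, which is locally integrable and of polynomial growth. The function $\widehat h$ is continuous, and $\widehat h_2(0)=\int f_1$ by Lemma \ref{BS}. By dominated convergence,
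\[
\widehat{\omega^R}\longrightarrow-\Big(\int f_1\Big)\int_0^\infty i\eta_\tau\widehat K_\tau\,d\tau=-\Big(\int f_1\Big)\widehat\Theta\quad\text{in }\mathcal S'(\R^2).\qedhere
\]
\end{proof}

\end{document}
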